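\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true, citecolor=blue, linkcolor=blue]{hyperref}

\newcounter{theorem}
\newtheorem{theorem}[theorem]{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\dr}{\mathrm{dr}}

\title[Nuclear dimension of extensions]{Nuclear dimension of extensions and of type I $\mathrm{C}^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

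\begin{abstract}
We prove that, for every ideal $I$ in a $\mathrm{C}^*$-algebra $A$, the nuclear dimension of $A$ is at most $\dimnuc I+\dimnuc(A/I)$ and at most $\max\{\dimnuc I,\dr(A/I)\}$. It follows that the nuclear dimension of a separable type I $\mathrm{C}^*$-algebra equals the topological dimension of its spectrum.
\end{abstract}

\renewcommand*{\thetheorem}{\Alph{theorem}}

\section*{Introduction}

Nuclear dimension (\cite{WZ10}) extends covering dimension from spaces to $\mathrm{C}^*$-algebras, and its finiteness is the regularity hypothesis behind the classification of simple nuclear $\mathrm{C}^*$-algebras. Which value does it take on a given algebra?

For simple algebras, the answer is known. Only $0$, $1$ and $\infty$ occur, and in the separable, nuclear, non-elementary case the value is finite precisely when the algebra absorbs the Jiang--Su algebra $\Z$ (\cite{CETWW,CE20}; see \cite{EHSSTW} for the completed Toms--Winter conjecture). A recent preprint \cite{OAI26} extends the bound $\dimnuc A\leq 1$ to all separable, nuclear, $\Z$-stable $\mathrm{C}^*$-algebras. Such algebras have no elementary subquotients. At the other extreme are the type I algebras, which are assembled from pieces of known dimension by taking extensions, possibly transfinitely often. To compute nuclear dimension here, one has to know how it behaves under extensions.

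For spaces, the rule is the sum theorem: the dimension of a compact metrisable space is the larger of the dimensions of a closed subset and its complement. The \emph{extension problem}, which goes back to \cite{WZ10} (see also \cite{STW}), asks whether likewise
\begin{equation}\label{eq:max}\tag{$*$}
\dimnuc A=\max\{\dimnuc I,\ \dimnuc(A/I)\}
\end{equation}
for every ideal $I$ in a $\mathrm{C}^*$-algebra $A$. The inequality $\geq$ always holds. The general upper bound of Winter and Zacharias is $\dimnuc I+\dimnuc(A/I)+1$ (\cite[Proposition 2.9]{WZ10}). It is obtained by approximating the ideal and the quotient with disjoint sets of colours.

Improvements have been found for particular extensions. Brake and Winter showed that the Toeplitz algebra has nuclear dimension one (\cite{BW19}). This was followed by results for the Cuntz--Toeplitz algebras (\cite{CT20}), for extensions of commutative algebras by the compact operators (\cite{GT22}), and for full extensions of $\mathcal O_\infty$-stable algebras by stable AF algebras (\cite{Ev22}). Most recently, Evington, Faurot and Schafhauser obtained improved estimates for full extensions with a stable ideal, and applied them to graph algebras (\cite{EFS26}).

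In this paper, we prove two estimates that impose no fullness or stability condition. The first says that nuclear dimension is subadditive on all extensions.

\begin{theorem}\label{thm:A}
Let $I$ be an ideal in a $\mathrm{C}^*$-algebra $A$. Then
\[
\dimnuc A\leq \dimnuc I+\dimnuc(A/I).
\]
\end{theorem}

The second is a non-commutative sum theorem. It measures the quotient by its decomposition rank (\cite{KW04}), and the ideal is again arbitrary.

\begin{theorem}\label{thm:B}
Let $I$ be an ideal in a $\mathrm{C}^*$-algebra $A$. Then
\[
\dimnuc A\leq \max\{\dimnuc I,\ \dr(A/I)\}.
\]
\end{theorem}

One cannot put decomposition rank on the left-hand side, since the Toeplitz algebra has infinite decomposition rank.

Let us explain the difficulty and the method. The sum theorem for spaces can be proved as follows. Colour a neighbourhood of the closed set coarsely, and colour the complement much more finely. Each fine piece that touches a coarse piece of its own colour is then attached to that piece. (The union theorem for asymptotic dimension in \cite{BD01} works in the same way.) In a $\mathrm{C}^*$-algebra, however, a fine piece is a matrix algebra. One part of it may overlap the coarse piece while another part lies deep inside the ideal, so it cannot be attached as a whole.

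We therefore cut each fine matrix algebra in two by a projection. One corner is attached to the coarse piece, and the other becomes orthogonal to it. The projection has to be compatible with just two positive elements, which record the position of the coarse piece and the weight carried by the fine piece. These almost commute, so the projection is supplied by Lin's theorem on almost commuting matrices (\cite{Lin97}).

The use of Lin's theorem to save a colour is due to Brake and Winter, and the idea of re-using one colour of the quotient for the ideal runs through the papers cited above. What is new here is that we cut inside the finite dimensional algebras that \emph{approximate} the ideal, rather than inside the ideal. Consequently, the ideal need not contain any projections, and no absorption theorem is required. In a general extension, one pair of colours can be spliced together in this way, which gives Theorem \ref{thm:A}. If the approximations of the quotient are contractive, then all pairs can be spliced at once, which gives Theorem \ref{thm:B}.

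Since Theorem \ref{thm:B} loses nothing, it can be iterated along a composition series of any length. This determines the nuclear dimension of every separable type I $\mathrm{C}^*$-algebra, extending the theorems for continuous trace algebras (\cite{KW04,WZ10}) and subhomogeneous algebras (\cite{Wi04}).

\begin{theorem}\label{thm:C}
Let $A$ be a separable type I $\mathrm{C}^*$-algebra. Choose any composition series for $A$ whose subquotients have continuous trace, and let $(X_\kappa)_\kappa$ be their spectra. Then
\[
\dimnuc A=\sup_\kappa\,\dim X_\kappa .
\]
\end{theorem}

The right-hand side is the \emph{topological dimension} of $A$ in the sense of Brown and Pedersen (\cite{BP09}). We also obtain a positive solution to the extension problem in the following cases. In each, only one of the two ends of the extension is restricted.

\begin{corollary}\label{cor:D}
Let $I$ be an ideal in a separable $\mathrm{C}^*$-algebra $A$. Then \eqref{eq:max} holds under any one of the following hypotheses:
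\begin{enumerate}[(i)]
\item $I$ is AF;
\item $A/I$ has a composition series in which every subquotient is either type I, or simple, nuclear, stably finite, $\Z$-stable and in the UCT class;
\item $I$ is subhomogeneous.
\end{enumerate}
\end{corollary}

Finally, our estimates combine with the $\Z$-stable theory to handle algebras with both kinds of subquotient. This is the only result of the paper that relies on \cite{OAI26}.

\begin{corollary}\label{cor:E}
Let $I$ be an ideal in a separable, nuclear $\mathrm{C}^*$-algebra $A$ that is not AF.
\begin{enumerate}[(i)]
\item If $I$ is $\Z$-stable and $A/I$ is type I of topological dimension $d$, then $\dimnuc A=\max\{1,d\}$.
\item If $A/I$ is $\Z$-stable, then $\dimnuc I\leq\dimnuc A\leq\dimnuc I+1$.
\end{enumerate}
\end{corollary}

We do not prove \eqref{eq:max} for all extensions. For example, if $I$ is a general algebra of nuclear dimension one and $A/I$ is a Kirchberg algebra, then our results leave the two values $1$ and $2$ open.

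\subsection*{Structure of Paper}

Section \ref{sec:prelim} collects the preliminary material. Section \ref{sec:cut} contains the cutting lemma, which is where Lin's theorem enters. In Section \ref{sec:ideal}, we put the approximations of the ideal into a convenient form. Section \ref{sec:splice} shows how to splice a colour of the quotient with a colour of the ideal. Theorems \ref{thm:A} and \ref{thm:B} are proved in Section \ref{sec:ext}. Theorem \ref{thm:C}, the corollaries and some examples are in Section \ref{sec:typeI}.

\numberwithin{theorem}{section}

\section{Preliminaries}\label{sec:prelim}

Ideals are closed and two-sided. The unitisation of $A$ is denoted by $A^\sim$ and its set of positive contractions by $A_{+,1}$. We abbreviate ``completely positive and contractive'' to c.p.c. Throughout, $\omega$ is a free ultrafilter on $\mathbb N$. We write $\prod_\omega A_j$ for the ultraproduct of a sequence of $\mathrm{C}^*$-algebras and $A_\omega$ for the ultrapower, in which $A$ sits as the constant sequences.

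\subsection{Order Zero Maps}

A c.p.c.\ map $\phi:C\to D$ is \emph{order zero} if it sends orthogonal positive elements to orthogonal elements. By \cite{WZ09}, such a map has the form $\phi=h\pi(\cdot)$, where $\pi:C\to D^{**}$ is a $^*$-homomorphism and $h\in D^{**}$ is a positive contraction commuting with $\pi(C)$. In particular,
\begin{equation}\label{eq:ozgeneral}
\|\phi(x)\phi(y)-\phi(x')\phi(y')\|\leq\|xy-x'y'\|,\qquad x,y,x',y'\in C.
\end{equation}
If $C$ is unital, then we may take $h=\phi(1)$, and so
\begin{equation}\label{eq:oz}
\phi(x)\phi(y)=\phi(1)\phi(xy)=\phi(xy)\phi(1),\qquad x,y\in C.
\end{equation}
Conversely, a c.p.c.\ map satisfying \eqref{eq:oz} is clearly order zero. An order zero map preserves positive parts, i.e.\ $\phi(x_+)=\phi(x)_+$ for self-adjoint $x$.

For a positive contraction $f\in C_0(0,1]$, the formula $f(\phi):=f(h)\pi(\cdot)$ defines a c.p.c.\ order zero map with values in $\mathrm{C}^*(\phi(C))$. We shall use $(\phi-\theta)_+$, which is within $\theta$ of $\phi$, and $\phi^{1/2}$, which satisfies
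\begin{equation}\label{eq:root}
\phi^{1/2}(x)\phi^{1/2}(y)=\phi(xy),\qquad x,y\in C.
\end{equation}

A c.p.c.\ order zero map from a finite dimensional $\mathrm{C}^*$-algebra into a quotient always has a c.p.c.\ order zero lift (\cite[Proposition 1.2.4]{Wi09}). In particular, this applies to maps into ultraproducts.

\subsection{Nuclear Dimension}

Recall from \cite{WZ10} that $\dimnuc A\leq n$ if the following holds. For every finite set $\F\subseteq A$ and $\epsilon>0$, there are a finite dimensional $\mathrm{C}^*$-algebra $F=F_0\oplus\dots\oplus F_n$, a c.p.c.\ map $\psi:A\to F$ and a completely positive map $\phi:F\to A$ such that $\|\phi\psi(x)-x\|<\epsilon$ for $x\in\F$ and each restriction $\phi_c:=\phi|_{F_c}$ is c.p.c.\ order zero. The indices $c$ are called \emph{colours}, and we write $\psi_c$ for the components of $\psi$. If $\phi$ can always be chosen contractive, then $\dr(A)\leq n$ (\cite{KW04}).

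We use the following standard facts from \cite[Section 2]{WZ10} and \cite[Section 3]{KW04}.
\begin{itemize}
\item Nuclear dimension does not increase on passing to ideals or quotients.
\item If $A$ is the closure of an increasing union of subalgebras of nuclear dimension at most $n$, then $\dimnuc A\leq n$.
\item A separable $\mathrm{C}^*$-algebra has nuclear dimension zero if and only if it has decomposition rank zero, if and only if it is AF.
\item For a separable continuous trace $\mathrm{C}^*$-algebra, both invariants equal the covering dimension of the spectrum.
\end{itemize}
We also need \cite[Proposition 3.2]{WZ10}: if $\dimnuc A\leq n$, then there is a net $(F^{(i)},\psi^{(i)},\phi^{(i)})_i$ of approximations as above, with $\phi^{(i)}\psi^{(i)}\to\mathrm{id}_A$ pointwise, for which the induced map $A\to\prod_iF^{(i)}/\bigoplus_iF^{(i)}$ is order zero.

It will be convenient to have a name for a single colour of an approximation.

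\begin{definition}
A map $\Lambda:A\to A_\omega$ is \emph{zero-dimensional} if there are finite dimensional $\mathrm{C}^*$-algebras $G_j$, c.p.c.\ maps $\lambda_j:A\to G_j$ and c.p.c.\ order zero maps $\mu_j:G_j\to A$ such that $\Lambda(x)=(\mu_j\lambda_j(x))_j$ for all $x\in A$. We call $(\mu_j(1))_j\in A_\omega$ the \emph{support} of this factorisation.
\end{definition}

\begin{lemma}\label{lem:colours}
Suppose that, for every finite set $\F\subseteq A_{+,1}$ and $\epsilon>0$, there are zero-dimensional maps $\Lambda_0,\dots,\Lambda_n:A\to A_\omega$ with $\|x-\sum_c\Lambda_c(x)\|<\epsilon$ for all $x\in\F$. Then $\dimnuc A\leq n$.
\end{lemma}

\begin{proof}
The same inequalities hold for the $j$-th terms of the factorisations, for some $j$. The direct sum of these terms is an approximation with $n+1$ colours. This suffices because $A_{+,1}$ spans $A$.
\end{proof}

Orthogonal pieces can share a colour. We need this in the following form, in which the size of the algebras $G_j$ plays no role.

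\begin{lemma}\label{lem:orthogonal}
Let $F$ be a finite dimensional $\mathrm{C}^*$-algebra, $\psi:A\to F$ a c.p.c.\ map and $\alpha:F\to A_\omega$ a c.p.c.\ order zero map. Let $\Lambda:A\to A_\omega$ be zero-dimensional, with a factorisation whose support $k$ satisfies $\alpha(1)k=0$. Then, for every $\theta>0$, there is a zero-dimensional map $\Lambda'$ with $\|\Lambda'-(\alpha\psi+\Lambda)\|\leq\theta$.
\end{lemma}

\begin{proof}
Let $(G_j,\lambda_j,\mu_j)$ be the factorisation. Set $h_j:=(1-\theta^{-1}\mu_j(1))_+\in A^\sim$ and $H_j:=\overline{h_jAh_j}$. Since $k$ annihilates $\alpha(F)$, the element $(h_j)_j$ acts as a unit on $\alpha(F)$. Hence, $\alpha(F)\subseteq\prod_\omega H_j$, and we may lift $\alpha$ to c.p.c.\ order zero maps $\alpha_j:F\to H_j$.

The range of $(\mu_j-\theta)_+$ is orthogonal to $H_j$. Therefore, the map $F\oplus G_j\to A$ given by $(y,z)\mapsto\alpha_j(y)+(\mu_j-\theta)_+(z)$ is c.p.c.\ order zero. Composing these maps with $\psi\oplus\lambda_j$ gives $\Lambda'$.
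\end{proof}

\subsection{Quasicentral Approximate Units}

Let $I$ be an ideal in $A$, and write $\bar a$ for the image of $a\in A$ in $A/I$. Let $A_0\subseteq A$ be a separable $\mathrm{C}^*$-subalgebra. From a quasicentral approximate unit of $I$ (\cite[Theorem 3.12.14]{Ped79}), we can select a sequence $(e_j)_j$ in $I_{+,1}$ such that $e:=(e_j)_j\in I_\omega$ satisfies
\begin{equation}\label{eq:qc}
ea=ae\quad\text{and}\quad\|(1-e)a\|\leq\|\bar a\|,\qquad a\in A_0.
\end{equation}
We say that such an $e$ is \emph{quasicentral for $A_0$}. Note that $(1-e)a=0$ for $a\in A_0\cap I$.

\subsection{Lin's Theorem}

Lin's theorem (\cite{Lin97}) says that two self-adjoint contractions in a matrix algebra that almost commute are close to two commuting self-adjoint matrices, with an estimate independent of the size of the matrices. Applying it in each direct summand gives the following.

\begin{theorem}[{\cite{Lin97}}]\label{thm:Lin}
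Let $(C_j)_j$ be a sequence of finite dimensional $\mathrm{C}^*$-algebras. Any two commuting self-adjoint elements of $\prod_\omega C_j$ can be represented by bounded sequences $(x_j)_j$ and $(y_j)_j$ of self-adjoint elements with $x_jy_j=y_jx_j$ for all $j$.
\end{theorem}

\section{Cutting}\label{sec:cut}

In this section, we construct the projections that cut a fine piece in two. In the application, $\rho$ will be the coarse piece as seen from the fine one, and $b$ will be the weight of the fine piece. The corner $q$ will be attached to the coarse piece, the corner $p$ will be orthogonal to it, and the remainder has small weight and will be discarded.

\begin{lemma}\label{lem:cut}
Let $\G=\prod_\omega G_j$ be an ultraproduct of finite dimensional $\mathrm{C}^*$-algebras. Let $F$ be a finite dimensional $\mathrm{C}^*$-algebra, $\rho:F\to\G$ a c.p.c.\ order zero map, and $b\in\G_{+,1}$ an element commuting with $\rho(F)$. Set $r:=\rho(1)$ and let $0<\theta<1$. Then there are orthogonal projections $q,p\in\G$, both commuting with $b$, such that
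\begin{enumerate}[(i)]
\item $q$ commutes with $\rho(F)$, and $rq\geq\theta^2q$;
\item $bp\geq\theta p$ and $\|b(1-q-p)\|\leq\theta$;
\item $(r-\theta b)_+\,p=0$.
\end{enumerate}
Moreover, $p$ is represented by a sequence of projections.
\end{lemma}

\begin{proof}
Set $\eta:=\theta^2$. Lift $\rho$ to c.p.c.\ order zero maps $\rho_j:F\to G_j$, and set $r_j:=\rho_j(1)$. Let $u_j$ be the spectral projection of $r_j$ for the interval $[\eta/4,1]$. It commutes with $\rho_j(F)$. By \eqref{eq:oz}, the formula
\[
\pi_j(y):=\rho_j(y)(r_ju_j)^{-1}
\]
defines a unital $^*$-homomorphism $\pi_j:F\to u_jG_ju_j$, where the inverse is taken in the corner. Let $C_j$ be the commutant of $\pi_j(F)$ in $u_jG_ju_j$, and note that $r_ju_j\in C_j$. Write $u$ and $\pi$ for the induced projection in $\G$ and the induced $^*$-homomorphism.

The element $b$ need not commute with $u$, so we first cut it down. Let $f:[0,1]\to[0,1]$ be continuous with $f=0$ on $[0,\eta/2]$ and $f=1$ on $[\eta,1]$, and set $b':=bf(r)=f(r)b$. As $f(r)=uf(r)=f(r)u$, we have $b'\in u\G u$. For $y\in F$,
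\[
\pi(y)f(r)=f(r)\pi(y)=\rho(y)g(r),\qquad\text{where }g(t):=f(t)/t,
\]
and this element commutes with $b$. Hence, $b'$ commutes with $\pi(F)$. Averaging a representative of $b'$ over the unitary group of $F$ shows that $b'\in\prod_\omega C_j$. Furthermore, $b'$ commutes with $ru\in\prod_\omega C_j$.

By Theorem \ref{thm:Lin}, we can represent $ru$ and $b'$ by sequences of commuting self-adjoint elements $x_j,y_j\in C_j$. Let $q_j\in C_j$ be the spectral projection of $x_j$ for $[\eta,\infty)$, and set $q:=(q_j)_j$. Then $q\leq u$, and $q$ commutes with $ru$, $\pi(F)$ and $b'$. Since $\rho(y)u=u\rho(y)=\pi(y)ru$, it follows that $q$ commutes with $\rho(F)$. By construction,
\begin{equation}\label{eq:qcut}
rq\geq\eta q\quad\text{and}\quad r(1-q)\leq\eta(1-q).
\end{equation}
This proves (i). It also gives $f(r)q=q$, and therefore
\[
bq=b'q=qb'=qb.
\]

Next, represent $b(1-q)$ by positive contractions $b_j\in(1-q_j)G_j(1-q_j)$. Let $p_j$ be the spectral projection of $b_j$ for $[\theta,1]$, and set $p:=(p_j)_j$. Then $p\leq1-q$, the projection $p$ commutes with $b$, and (ii) holds.

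It remains to prove (iii). We have $(r-\eta)_+p=0$ by \eqref{eq:qcut}, and $(\theta-b)_+p=0$ by (ii). Since $r$ and $b$ commute and $r-\theta b=(r-\eta)+\theta(\theta-b)$,
\[
0\leq(r-\theta b)_+\leq(r-\eta)_++\theta(\theta-b)_+ .
\]
Thus $p(r-\theta b)_+p=0$, which gives (iii).
\end{proof}

\section{Approximating the Ideal}\label{sec:ideal}

We now choose approximations of the ideal that are much finer than any data fixed in advance. Working in the ultrapower turns the resulting estimates into identities. Part (iii) below is a form of the multiplicative domain argument of \cite[Lemma 3.6]{KW04}.

\begin{lemma}\label{lem:fine}
Let $I$ be an ideal in a $\mathrm{C}^*$-algebra $A$ with $\dimnuc I\leq m$. Let $A_0\subseteq A$ be a separable $\mathrm{C}^*$-subalgebra, let $e\in I_\omega$ be quasicentral for $A_0$, and set $D:=\mathrm{C}^*(1,A_0,e)\subseteq(A^\sim)_\omega$.

Then, for $c=0,\dots,m$, there are finite dimensional $\mathrm{C}^*$-algebras $G_{c,j}$, c.p.c.\ maps $A^\sim\to G_{c,j}$ and c.p.c.\ order zero maps $G_{c,j}\to I$ such that the induced maps
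\[
\lambda_c:(A^\sim)_\omega\to\G_c:=\prod\nolimits_\omega G_{c,j},\qquad\mu_c:\G_c\to I_\omega
\]
have the following properties:
\begin{enumerate}[(i)]
\item the restriction of $\lambda_c$ to $D$ is order zero;
\item $\sum_{c=0}^m\mu_c\lambda_c(d)=ed$ for all $d\in D$;
\item $d\,\mu_c(\lambda_c(d')z)=\mu_c(\lambda_c(dd')z)$ for all $d,d'\in D$ and $z\in\G_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Note that $e$ is central in $D$. Let $(d^{(k)})_k$ be a dense sequence in $D$, and choose bounded representatives $(d^{(k)}_j)_j$ in $A^\sim$. We arrange that $d^{(1)}_j=1$ for all $j$. Let $S_j\subseteq I$ be the finite set
\[
S_j:=\{e_j^{1/2}d_j^{(k)}d_j^{(l)}e_j^{1/2}:k,l\leq j\}.
\]
By \cite[Proposition 3.2]{WZ10} and \eqref{eq:ozgeneral}, there are finite dimensional algebras $G_{c,j}$, c.p.c.\ maps $\psi_{c,j}:I\to G_{c,j}$ and c.p.c.\ order zero maps $\phi_{c,j}:G_{c,j}\to I$ such that
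\begin{align}
\Big\|\sum_c\phi_{c,j}\psi_{c,j}(x)-x\Big\|&\leq\frac1j,\label{eq:fine1}\\
\|\psi_{c,j}(x)\psi_{c,j}(y)-\psi_{c,j}(x')\psi_{c,j}(y')\|&\leq\|xy-x'y'\|+\frac1j\label{eq:fine2}
\end{align}
for all $x,y,x',y'\in S_j$. Let $\lambda_c$ be induced by the maps $a\mapsto\psi_{c,j}(e_j^{1/2}ae_j^{1/2})$, and let $\mu_c$ be induced by the maps $\phi_{c,j}$. The map $\mu_c$ is order zero because \eqref{eq:oz} holds in each coordinate.

Property (ii) follows from \eqref{eq:fine1} and density. For $d,d'\in D$, we have $(ed)(ed')=e(edd')$. So \eqref{eq:fine2} and density give $\lambda_c(d)\lambda_c(d')=\lambda_c(1)\lambda_c(dd')$, which proves (i).

For (iii), write $\lambda_c^{1/2}$ for the square root of the order zero map $\lambda_c|_D$. Fix $d\in D$ and set
\[
X_c:=d\,\mu_c^{1/2}(\lambda_c^{1/2}(1))-\mu_c^{1/2}(\lambda_c^{1/2}(d)).
\]
Applying \eqref{eq:root} to both $\mu_c$ and $\lambda_c$, we get
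\[
X_cX_c^*=d\,\mu_c\lambda_c(1)\,d^*-d\,\mu_c\lambda_c(d^*)-\mu_c\lambda_c(d)\,d^*+\mu_c\lambda_c(dd^*).
\]
By (ii), $\sum_cX_cX_c^*=ded^*-ded^*-edd^*+edd^*=0$. Hence, every $X_c$ is zero. Multiplying the equation $X_c=0$ on the right by $\mu_c^{1/2}(\lambda_c^{1/2}(d')z)$ and using \eqref{eq:root} again gives (iii).
\end{proof}

\section{Splicing}\label{sec:splice}

The next proposition is the main step of the paper. It shows that a coarse piece $\Psi$ and a fine piece can share a colour, provided that, where $\Psi$ is non-zero, the elements being approximated already look like elements of $\Psi(F)$ up to a common weight $w$.

\begin{proposition}\label{prop:splice}
In the setting of Lemma \ref{lem:fine}, fix a colour $c$ and write $\lambda,\mu,\G$ for $\lambda_c,\mu_c,\G_c$. Suppose we are given
\begin{itemize}
\item a finite dimensional $\mathrm{C}^*$-algebra $F$ and c.p.c.\ maps $\psi:A\to F$ and $\Theta:A\to A$;
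\item a c.p.c.\ order zero map $\Psi:F\to D\cap A_\omega$ with $\Psi(1)\leq1-e$;
\item an element $w\in D_{+,1}$ commuting with $\Psi(F)$.
\end{itemize}
Let $0<\theta<1$. Then there is a zero-dimensional map $\Lambda:A\to A_\omega$ such that
\begin{equation}\label{eq:spliceconclusion}
\|\Lambda(x)-\Psi(\psi(x))-\mu\lambda(\Theta(x))\|\leq6\theta^{1/2}
\end{equation}
for every $x\in A_{+,1}$ that satisfies
\begin{equation}\label{eq:splicehyp}
\Theta(x)\in A_0,\qquad\Theta(x)\leq w,\qquad\|\Theta(x)\Psi(1)-w\Psi(\psi(x))\|\leq\theta^3.
\end{equation}
\end{proposition}

\begin{proof}
Set
\[
\rho:=\lambda\circ\Psi,\qquad r:=\rho(1),\qquad b:=\lambda(w).
\]
Since $\lambda|_D$ is order zero, so is $\rho$. By \eqref{eq:oz}, $b$ commutes with $\rho(F)$, because $w$ commutes with $\Psi(F)$. Let $q,p\in\G$ be the projections provided by Lemma \ref{lem:cut}.

Let $v$ be the inverse of $rq$ in $q\G q$, so that $\|v\|\leq\theta^{-2}$. Then $\sigma(y):=\rho(y)v$ defines a $^*$-homomorphism $\sigma:F\to q\G q$ with $\sigma(1)=q$, and its range commutes with $b$. Write $\Psi_\theta:=(\Psi-\theta)_+$, and define a completely positive map $\alpha:F\to A_\omega$ by
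\begin{equation}\label{eq:alpha}
\alpha(y):=\Psi_\theta(y)+\mu(b\sigma(y)).
\end{equation}
This is the coarse piece with the corner $q$ attached. The proof has three steps.

\emph{Step 1: $\alpha$ is c.p.c.\ order zero.} We have $bq\leq b\leq\lambda(1)$. By Lemma \ref{lem:fine}(ii), $\mu\lambda(1)\leq e$. Therefore, $\alpha(1)\leq(1-e)+e=1$.

Let $y,y'\in F$ be positive with $yy'=0$. Each of the two summands in \eqref{eq:alpha} is order zero, so we need only consider the cross terms. By Lemma \ref{lem:fine}(iii),
\[
\Psi_\theta(y)\,\mu(\lambda(w)\sigma(y'))=\mu\big(\lambda(\Psi_\theta(y)w)\,\sigma(y')\big).
\]
Using $\sigma(y')=\lambda(\Psi(y'))v$ and \eqref{eq:oz}, we find that
\[
\lambda(\Psi_\theta(y)w)\,\sigma(y')=\lambda(1)\,\lambda\big(\Psi_\theta(y)w\Psi(y')\big)\,v=0,
\]
since $w$ commutes with $\Psi(F)$ and $\Psi_\theta(y)\Psi(y')=0$. The other cross term vanishes on exchanging $y$ with $y'$ and taking adjoints. Hence, $\alpha(y)\alpha(y')=0$.

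\emph{Step 2: $\alpha(1)\mu(p)=0$.} Since $bq$ and $p$ are orthogonal positive elements, $\mu(bq)\mu(p)=0$. It remains to show that $\Psi_\theta(1)\mu(p)=0$.

The positive contractions $\Psi(1)$ and $w$ commute, so
\[
0\leq\Psi_\theta(1)w=(\Psi(1)w-\theta w)_+\leq(\Psi(1)-\theta w)_+ .
\]
As $\lambda|_D$ preserves positive parts, it follows that
\[
0\leq\lambda(\Psi_\theta(1)w)\leq(r-\theta b)_+ .
\]
By Lemma \ref{lem:cut}(iii), $\lambda(\Psi_\theta(1)w)p=0$. By Lemma \ref{lem:cut}(ii), there is $z\in p\G p$ with $p=bz=\lambda(w)z$. Lemma \ref{lem:fine}(iii) now gives
\[
\Psi_\theta(1)\mu(p)=\mu\big(\lambda(\Psi_\theta(1)w)z\big)=0.
\]

\emph{Step 3: the approximation.} Let $x\in A_{+,1}$ satisfy \eqref{eq:splicehyp}, and write $d:=\Theta(x)$ and $y:=\psi(x)$. By \eqref{eq:oz},
\[
\lambda(d)r-b\rho(y)=\lambda(1)\,\lambda\big(d\Psi(1)-w\Psi(y)\big),
\]
which has norm at most $\theta^3$. Multiplying on the right by $v$ gives
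\begin{equation}\label{eq:onq}
\|\lambda(d)q-b\sigma(y)\|\leq\theta.
\end{equation}
The element $b\sigma(y)$ is self-adjoint and lies in $q\G q$. So \eqref{eq:onq} also yields $\|q\lambda(d)(1-q)\|\leq\theta$, and hence
\begin{equation}\label{eq:splitq}
\|\lambda(d)-b\sigma(y)-(1-q)\lambda(d)(1-q)\|\leq2\theta.
\end{equation}

Next, $0\leq d\leq w$ implies $\lambda(d)^2\leq\lambda(d)\leq b$. By Lemma \ref{lem:cut}(ii), we obtain $\|\lambda(d)(1-q-p)\|\leq\theta^{1/2}$. Therefore,
\begin{equation}\label{eq:splitp}
\|(1-q)\lambda(d)(1-q)-p\lambda(d)p\|\leq2\theta^{1/2}.
\end{equation}
Combining \eqref{eq:splitq} and \eqref{eq:splitp} with $\|\Psi-\Psi_\theta\|\leq\theta$, we get
\begin{equation}\label{eq:almostdone}
\|\Psi(y)+\mu\lambda(d)-\alpha(y)-\mu(p\lambda(d)p)\|\leq3\theta+2\theta^{1/2}\leq5\theta^{1/2}.
\end{equation}

Let $(p_j)_j$ be a sequence of projections representing $p$. The map $x\mapsto\mu(p\lambda(\Theta(x))p)$ is zero-dimensional: it factors through the algebras $p_jG_{c,j}p_j$, with support $\mu(p)$. By Steps 1 and 2 and Lemma \ref{lem:orthogonal}, its sum with $\alpha\psi$ is within $\theta$ of a zero-dimensional map $\Lambda$. Now \eqref{eq:spliceconclusion} follows from \eqref{eq:almostdone}.
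\end{proof}

\section{Nuclear Dimension of Extensions}\label{sec:ext}

In this section, we prove Theorems \ref{thm:A} and \ref{thm:B}. They correspond to two ways of satisfying \eqref{eq:splicehyp}. For the first, we pass to a map $\Theta$ that agrees modulo the ideal with a single colour of the quotient.

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $m:=\dimnuc I$ and $n:=\dimnuc(A/I)$ are finite. Let $\F\subseteq A_{+,1}$ be finite and let $0<\theta<1$. Choose finite dimensional algebras $F_c$, c.p.c.\ maps $\psi_c:A/I\to F_c$ and c.p.c.\ order zero maps $\phi_c:F_c\to A/I$, for $c=0,\dots,n$, such that
\[
\Big\|\bar x-\sum_{c=0}^n\phi_c\psi_c(\bar x)\Big\|<\theta,\qquad x\in\F.
\]
Lift each $\phi_c$ to a c.p.c.\ order zero map $\Phi_c:F_c\to A$.

We first set aside the colours $1,\dots,n$. Let $f=(f_j)_j\in I_\omega$ be quasicentral for the algebra generated by $\F$ and the ranges of all the $\Phi_c$. The maps $(1-f)\Phi_c:F_c\to A_\omega$ are c.p.c.\ order zero, so they lift to sequences of c.p.c.\ order zero maps $\Phi_{c,j}:F_c\to A$. By \eqref{eq:qc},
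\[
\Big\|x-fx-\sum_{c=0}^n(1-f)\Phi_c(\psi_c(\bar x))\Big\|<\theta,\qquad x\in\F.
\]
Hence, we can fix an index $i$ such that the map $\Theta:A\to A$ given by
\[
\Theta(x):=f_i^{1/2}xf_i^{1/2}+(1-f_i)^{1/2}\Phi_0(\psi_0(\bar x))(1-f_i)^{1/2}
\]
satisfies
\begin{equation}\label{eq:A1}
\Big\|x-\Theta(x)-\sum_{c=1}^n\Phi_{c,i}(\psi_c(\bar x))\Big\|<\theta,\qquad x\in\F.
\end{equation}
Each of the $n$ maps $x\mapsto\Phi_{c,i}(\psi_c(\bar x))$ is zero-dimensional. We now show that $m+1$ further colours suffice for $\Theta$.

Set
\[
w:=f_i+(1-f_i)^{1/2}\Phi_0(1)(1-f_i)^{1/2}\in A_{+,1}.
\]
Then $0\leq\Theta(x)\leq w$ for all $x\in A_{+,1}$. In particular, $\Theta$ is c.p.c. Moreover,
\begin{equation}\label{eq:modI}
\Theta(x)-\Phi_0(\psi_0(\bar x))\in I\quad\text{and}\quad w-\Phi_0(1)\in I.
\end{equation}

Let $A_0$ be the $\mathrm{C}^*$-algebra generated by $\Theta(\F)$, $w$ and $\Phi_0(F_0)$. Let $e$ be quasicentral for $A_0$, and apply Lemma \ref{lem:fine} to obtain $\lambda_c$ and $\mu_c$ for $c=0,\dots,m$. Set $\Psi:=(1-e)\Phi_0$. This is a c.p.c.\ order zero map into $D\cap A_\omega$ with $\Psi(1)\leq1-e$.

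Recall that $1-e$ annihilates $A_0\cap I$, and that $\Phi_0(1)$ commutes with $\Phi_0(F_0)$. It therefore follows from \eqref{eq:modI} that $w$ commutes with $\Psi(F_0)$, and that
\[
(1-e)\Theta(x)=\Psi(\psi_0(\bar x)),\qquad\Theta(x)\Psi(1)=w\Psi(\psi_0(\bar x)),\qquad x\in\F.
\]
By the first identity and Lemma \ref{lem:fine}(ii),
\begin{equation}\label{eq:A2}
\Theta(x)=\Big(\Psi(\psi_0(\bar x))+\mu_0\lambda_0(\Theta(x))\Big)+\sum_{c=1}^m\mu_c\lambda_c(\Theta(x)),\qquad x\in\F.
\end{equation}
By the second identity, every $x\in\F$ satisfies \eqref{eq:splicehyp} for the map $x\mapsto\psi_0(\bar x)$. So Proposition \ref{prop:splice} provides a zero-dimensional map that is within $6\theta^{1/2}$ of the bracketed term on $\F$. The $m$ maps $\mu_c\lambda_c\Theta$, for $c=1,\dots,m$, are zero-dimensional as well.

By \eqref{eq:A1} and \eqref{eq:A2}, we have approximated the inclusion $A\to A_\omega$ on $\F$, to within $\theta+6\theta^{1/2}$, by a sum of $n+1+m$ zero-dimensional maps. Since $\theta$ was arbitrary, $\dimnuc A\leq m+n$ by Lemma \ref{lem:colours}.
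\end{proof}

For Theorem \ref{thm:B}, we take $\Theta$ to be the identity map and $w=1$. Contractivity of the approximations of the quotient then gives \eqref{eq:splicehyp} in every colour simultaneously.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $n:=\max\{\dimnuc I,\dr(A/I)\}$ is finite. Let $\F\subseteq A_{+,1}$ be finite and let $0<\theta<1$. Choose $\delta>0$ with $\delta+(3\delta)^{1/2}\leq\theta^3$.

There are a finite dimensional algebra $F=F_0\oplus\dots\oplus F_n$ and c.p.c.\ maps $\psi:A/I\to F$ and $\phi:F\to A/I$, with each $\phi_c$ order zero, such that
\[
\|\phi\psi(\bar x)-\bar x\|\leq\delta\quad\text{and}\quad\|\phi\psi(\bar x^2)-\bar x^2\|\leq\delta,\qquad x\in\F.
\]
We recall the estimate of \cite[Lemma 3.6]{KW04}. Let $x\in\F$ and set $y:=\psi(\bar x)$. By the Schwarz inequality,
\[
0\leq\phi(y^2)-\phi(y)^2\leq\phi\psi(\bar x^2)-\phi\psi(\bar x)^2\leq3\delta.
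\]
Since $\phi$ is c.p.c., Stinespring's theorem gives
\[
\|\phi(yz)-\phi(y)\phi(z)\|\leq\|\phi(y^2)-\phi(y)^2\|^{1/2}\|z\|,\qquad z\in F.
\]
Taking $z$ to be the unit of $F_c$, we obtain
\begin{equation}\label{eq:B1}
\|\bar x\,\phi_c(1)-\phi_c(\psi_c(\bar x))\|\leq\delta+(3\delta)^{1/2}\leq\theta^3,\qquad x\in\F.
\end{equation}

Lift each $\phi_c$ to a c.p.c.\ order zero map $\Phi_c:F_c\to A$. Let $A_0$ be the $\mathrm{C}^*$-algebra generated by $\F$ and the ranges of the $\Phi_c$. Let $e$ be quasicentral for $A_0$, and apply Lemma \ref{lem:fine} with $m=n$. Set $\Psi_c:=(1-e)\Phi_c$. By \eqref{eq:qc} and Lemma \ref{lem:fine}(ii),
\begin{equation}\label{eq:B2}
\Big\|x-\sum_{c=0}^n\big(\Psi_c(\psi_c(\bar x))+\mu_c\lambda_c(x)\big)\Big\|\leq\delta,\qquad x\in\F.
\end{equation}
By \eqref{eq:qc} and \eqref{eq:B1},
\[
\|x\Psi_c(1)-\Psi_c(\psi_c(\bar x))\|\leq\theta^3,\qquad x\in\F.
\]
Thus, for each $c$, every $x\in\F$ satisfies \eqref{eq:splicehyp} with $\Theta=\mathrm{id}_A$ and $w=1$. By Proposition \ref{prop:splice}, the $c$-th summand in \eqref{eq:B2} is within $6\theta^{1/2}$ of a zero-dimensional map $\Lambda_c$ on $\F$. Hence,
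\[
\Big\|x-\sum_{c=0}^n\Lambda_c(x)\Big\|\leq\theta^3+6(n+1)\theta^{1/2},\qquad x\in\F.
\]
Since $\theta$ was arbitrary, $\dimnuc A\leq n$ by Lemma \ref{lem:colours}.
\end{proof}

\section{Composition Series and Type I $\mathrm{C}^*$-Algebras}\label{sec:typeI}

A \emph{composition series} for a $\mathrm{C}^*$-algebra $B$ is an increasing family of ideals $(B_\kappa)_{\kappa\leq\gamma}$, indexed by ordinals, such that $B_0=0$, $B_\gamma=B$, and $B_\kappa=\overline{\bigcup_{\nu<\kappa}B_\nu}$ for every limit ordinal $\kappa$. Its \emph{subquotients} are the algebras $B_{\kappa+1}/B_\kappa$. Every type I $\mathrm{C}^*$-algebra has a composition series whose subquotients have continuous trace (\cite[Theorem 6.2.11]{Ped79}).

\begin{theorem}\label{thm:series}
Let $I$ be an ideal in a $\mathrm{C}^*$-algebra $A$, and let $(B_\kappa)_{\kappa\leq\gamma}$ be a composition series for $A/I$. Then
\[
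\dimnuc A\leq\max\Big\{\dimnuc I,\ \sup_{\kappa<\gamma}\dr(B_{\kappa+1}/B_\kappa)\Big\}.
\]
\end{theorem}

\begin{proof}
Write $n$ for the right-hand side, which we may assume is finite. Let $A_\kappa\subseteq A$ be the preimage of $B_\kappa$. We show by transfinite induction that $\dimnuc A_\kappa\leq n$. This holds for $A_0=I$. Since $A_{\kappa+1}/A_\kappa\cong B_{\kappa+1}/B_\kappa$, the successor step is Theorem \ref{thm:B}. At a limit ordinal, $A_\kappa$ is the closure of the increasing union of the earlier ideals, so the bound persists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The subquotient with spectrum $X_\kappa$ has nuclear dimension and decomposition rank equal to $\dim X_\kappa$. As nuclear dimension does not increase on passing to subquotients, $\dimnuc A\geq\sup_\kappa\dim X_\kappa$. The reverse inequality is Theorem \ref{thm:series} with $I=0$.
\end{proof}

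\begin{proof}[Proof of Corollary \ref{cor:D}]
Only the inequality $\leq$ in \eqref{eq:max} needs proof. In case (i), it is immediate from Theorem \ref{thm:A}.

For (ii), refine the composition series so that its type I subquotients have continuous trace. We claim that every subquotient $Q$ then satisfies $\dr(Q)=\dimnuc Q$. This is known when $Q$ has continuous trace. Otherwise, $Q$ is simple, separable, nuclear, stably finite, $\Z$-stable and in the UCT class. Then $\dr(Q)\leq1$ by \cite[Section 7]{CE20}, which uses \cite{TWW17}. The claim follows because both invariants vanish exactly when $Q$ is AF. Hence, $\dr(Q)\leq\dimnuc(A/I)$ for every $Q$, and Theorem \ref{thm:series} applies.

For (iii), write $n$ for the right-hand side of \eqref{eq:max}, and let $J:=\{a\in A:aI=Ia=0\}$. Since $J\cap I=0$, the ideal $J$ is isomorphic to an ideal of $A/I$, so $\dimnuc J\leq n$. The algebra $A/J$ embeds in the multiplier algebra of $I$. It is therefore subhomogeneous, and in particular type I. It contains a copy of $I$ as an ideal, with quotient $A/(I+J)$, and this is a type I quotient of $A/I$. By (ii), $\dimnuc(A/J)\leq n$. Applying (ii) once more, now to the ideal $J$ of $A$, gives $\dimnuc A\leq n$.
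\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:E}]
By \cite{OAI26}, every separable, nuclear, $\Z$-stable $\mathrm{C}^*$-algebra has nuclear dimension at most $1$. So (ii) follows from Theorem \ref{thm:A}. In case (i), Corollary \ref{cor:D}(ii) and Theorem \ref{thm:C} give $\dimnuc A=\max\{\dimnuc I,d\}$. This equals $\max\{1,d\}$, because $\dimnuc I\leq1$ and $A$ is not AF.
\end{proof}

For tensor products, the general estimate of \cite[Proposition 2.3]{WZ10} multiplies the numbers of colours. In the type I case, we can now replace it by the classical additive one.

\begin{corollary}
Let $A$ and $B$ be separable type I $\mathrm{C}^*$-algebras. Then
\[
\dimnuc(A\otimes B)\leq\dimnuc A+\dimnuc B.
\]
\end{corollary}

\begin{proof}
Take composition series $(A_\kappa)$ and $(B_\nu)$ whose subquotients have continuous trace, with spectra $X_\kappa$ and $Y_\nu$. Order the ideals $A_\kappa\otimes B+A_{\kappa+1}\otimes B_\nu$ lexicographically. Together with $A\otimes B$, they form a composition series for $A\otimes B$ whose non-zero subquotients have continuous trace and spectra $X_\kappa\times Y_\nu$. Since $\dim(X_\kappa\times Y_\nu)\leq\dim X_\kappa+\dim Y_\nu$, the result follows from Theorem \ref{thm:C}.
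\end{proof}

We end with some computations that can be read off from known composition series. Here $\K$ denotes the compact operators.

\begin{remark}
(a) Let $\mathcal T$ be the Toeplitz algebra. Then $\mathcal T^{\otimes k}$ has a composition series with subquotients $C(\mathbb T^k)$ and algebras of the form $C(\mathbb T^l)\otimes\K$ with $l<k$. Hence, $\dimnuc\mathcal T^{\otimes k}=k$. The case $k=1$ is the theorem of \cite{BW19}.

(b) Let $K$ be a simply connected, semisimple, compact Lie group with maximal torus $T$, and let $0<q<1$. The algebra $C(K_q)$ of the corresponding quantum group has a composition series whose subquotients are $C(T)$ and finite direct sums of copies of $C(T)\otimes\K$ (see \cite{NT12}). Hence, $\dimnuc C(K_q)$ is the rank of $K$.

(c) The Toeplitz $\mathrm{C}^*$-algebra of an irreducible bounded symmetric domain has a finite composition series with subquotients stably isomorphic to $C(S_k)$, where $S_k$ is the manifold of tripotents of rank $k$ (\cite{Up84}). Hence, its nuclear dimension is $\max_k\dim S_k$.
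\end{remark}

\end{document}
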